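\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\wS}{\widetilde S}
\newcommand{\wR}{\widetilde{\mathcal R}}
\DeclareMathOperator{\sgn}{sgn}

\title{Two-Sided Hanson--Wright Inequalities for\\ Sparse and Arbitrary Independent Random Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal constants, every moment of order $r\ge2$ of a quadratic form in independent centered random variables. No regularity of the distributions is assumed. The answer is a deterministic variational expression in the matrix and the one-dimensional tails. For symmetric variables we also obtain matching upper and lower tail estimates.

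In particular, we find the optimal Hanson--Wright inequality for sparse $\alpha$-subexponential vectors, for every $\alpha\in(0,\infty]$, every matrix and all sparsity parameters. This answers a question of He, Wang and Zhu. For matrices with entries $\pm1$ it improves the known Bennett-type moment bounds by a factor that can be of order $\sqrt r$. The upper bound is proved by conditioning on a large deviation and revealing a random set of coordinates. The lower bound is proved by explicit changes of measure.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $X=(X_1,\dots,X_n)^T$ have independent centered coordinates, and let $A=(a_{ij})$ be a real symmetric matrix with zero diagonal. If the $X_i$ are sub-gaussian with parameter $K$, the Hanson--Wright inequality \cite{HW71,RV13} states that
\[
\|X^TAX\|_r\lesssim K^2\big(\sqrt r\,\|A\|_F+r\|A\|\big),\qquad r\ge2.
\]
This is sharp for Gaussian vectors, but it loses a great deal when the coordinates are usually zero. He, Wang and Zhu \cite{HWZ} introduced the following class to describe that situation.

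\begin{definition}
Let $\alpha\in(0,\infty]$, $K>0$ and $p\in(0,1]^n$. The class $\mathcal S_\alpha(p,K)$ of \emph{sparse $\alpha$-subexponential vectors} consists of all $X$ with independent centered coordinates such that $\E|X_i|^s\le p_i(Ks^{1/\alpha})^s$ for all $i$ and all $s\ge1$.
\end{definition}

In terms of moments, their main theorem says that for $X\in\mathcal S_\alpha(p,K)$,
\begin{equation}\label{eq:HWZ}
\|X^TAX\|_r\lesssim_\alpha K^2\Big(\sqrt r\Big(\sum_{i,j}a_{ij}^2p_ip_j\Big)^{1/2}
+r\max_i\sum_j|a_{ij}|p_j+r^{\max\{2,2/\alpha\}}\max_{i,j}|a_{ij}|\Big).
\end{equation}
For $\alpha>1$ they also divide the last term by a Bennett-type power of a logarithm. Neither bound contains the classical inequality when $p_i=1$, and \cite[Section 2]{HWZ} leaves open the following question, already for Bernoulli vectors.

\begin{center}
\emph{Is there a Hanson--Wright inequality that is optimal at every level of sparsity?}
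\end{center}

We give such an inequality. We first treat variables with values in $\{-1,0,1\}$ and arbitrary unequal probabilities. Every distribution can be reduced to this case, so we obtain a two-sided estimate for all quadratic forms in independent variables.

\medskip
\noindent\textbf{Notations:} We write $\|Z\|_r=(\E|Z|^r)^{1/r}$ and $r'=r/(r-1)$. The letters $C,c$ denote positive universal constants that may change from line to line, and $\lesssim,\asymp$ hide such constants. A subscript $\alpha$ allows dependence on $\alpha$. The $i$-th row of $A$ is $a_i$. Relative entropy is denoted by $D(\nu\|\mu)$ and mutual information by $I(\cdot\,;\cdot)$. Except in Section~\ref{sec:general}, $A$ is symmetric with zero diagonal.

\subsection{A two-sided inequality for sparse signs}

Let $V$ be a finite set and $p\in(0,1]^V$. A vector of \emph{sparse signs with weights $p$} is a vector $\eta=(\eta_i)_{i\in V}$ with independent coordinates such that
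\[
\Prob(\eta_i=1)=\Prob(\eta_i=-1)=p_i/2,\qquad \Prob(\eta_i=0)=1-p_i.
\]
For $u\in\R$ and $w>0$, put
\[
\psi(u,w):=|u|\log(1+|u|/w).
\]
This is comparable to the exponent in Bennett's inequality. The associated convex body is
\[
B_r:=\Big\{x\in\R^V:\ |x_i|\le\min\{1,e^rp_i\}\text{ for all }i,\quad \sum_i\psi(x_i,p_i)\le r\Big\}.
\]

\begin{definition}\label{def:adm}
Let $q\in\R^V$, and let $z$ be a symmetric matrix with zero diagonal and rows $z_i$. The pair $(q,z)$ is \emph{$r$-admissible} if:
\begin{enumerate}
\item[(A1)] $p_i\le q_i\le\min\{1,e^rp_i\}$ for all $i$, and $\sum_iq_i\log(q_i/p_i)\le r$;
\item[(A2)] $z_i/q_i\in B_r$ for all $i$;
\item[(A3)] the numbers $h_i:=\sum_j\psi(z_{ij},q_iq_j)$ satisfy $h_i\le q_i\log(e/q_i)$ for all $i$, and $\sum_ih_i\le r$.
\end{enumerate}
\end{definition}

One should think of $\eta$ conditioned on an event of probability $e^{-r}$. Then $q_i$ is the new probability that $\eta_i\ne0$, $z_{ij}$ is a covariance, and $\psi(z_{ij},q_iq_j)$ is the information needed to create that covariance. The first condition in (A3) says that a coordinate shares no more information with the others than its own entropy.

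Define $\Phi_r(A,p):=\cO_r+\cF_r+\cR_r$, where
\begin{gather*}
\cO_r:=\sup_{x,y\in B_r}x^TAy,\qquad
\cF_r:=\sup_{(q,z)\ r\text{-admissible}}\ \sum_{i,j}a_{ij}z_{ij},\\
\cR_r:=\Big(\sum_ip_i\sup_{x\in B_r}\langle a_i,x\rangle^r+\sum_{i,j}p_ip_j|a_{ij}|^r\Big)^{1/r},
\end{gather*}
and the supremum in $\cR_r$ is taken before the power. The terms $\cO_r$ and $\cF_r$ replace the operator norm and the Frobenius norm. The term $\cR_r$ accounts for a single rare coordinate.

\begin{theorem}\label{thm:signs}
Let $\eta$ be a vector of sparse signs with weights $p$. For every $r\ge2$,
\[
c\,\Phi_r(A,p)\le\|\eta^TA\eta\|_r\le C\,\Phi_r(A,p).
\]
\end{theorem}

We also allow $V$ to be countable, provided that $\sum_ip_i<\infty$. We then define $\Phi_r(A,p)$ as the supremum of its values on finite subsets of $V$. Almost surely only finitely many $\eta_i$ are nonzero. By Jensen's inequality and Fatou's lemma, the $L_r$ norms of the finite subsums increase to $\|\eta^TA\eta\|_r$. So Theorem~\ref{thm:signs} holds in this case too.

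\subsection{The optimal inequality for sparse $\alpha$-subexponential vectors}

To pass to other distributions we split each coordinate into levels. Let $\pi=(\pi_{il})_{i\in[n],\,l\in\mathbb Z}$ be summable weights in $[0,1]$. On the index set $\{(i,l):\pi_{il}>0\}$ define
\[
\widehat A_{(i,l),(j,m)}:=4^{l+m}a_{ij}.
\]
For $\alpha<\infty$, let $\pi^\alpha_{il}:=p_i\exp(1-4^{\alpha l})$ if $l\ge0$, and $\pi^\alpha_{il}:=0$ if $l<0$. For $\alpha=\infty$, keep only $\pi^\infty_{i0}:=p_i$.

\begin{theorem}\label{thm:alpha}
Let $\alpha\in(0,\infty]$, $p\in(0,1]^n$ and $r\ge2$, and put $\Phi:=\Phi_r(\widehat A,\pi^\alpha)$.
\begin{enumerate}
\item[(a)] Every $X\in\mathcal S_\alpha(p,K)$ satisfies
\[
\|X^TAX\|_r\le CK^2\Phi\qquad\text{and}\qquad\Prob\big(|X^TAX|>eCK^2\Phi\big)\le e^{-r}.
\]
\item[(b)] Let $X_i=\delta_iW_i$ with all factors independent, where $\delta_i\sim\mathrm{Ber}(p_i)$ and $W_i$ is symmetric with $\Prob(|W_i|>t)=e^{-t^\alpha}$ (a random sign if $\alpha=\infty$). Then $X\in\mathcal S_\alpha(p,C_\alpha)$ and $\|X^TAX\|_r\ge c_\alpha\Phi$. If also $r\ge\max_i\log(1/p_i)$, then
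\[
\Prob\big(|X^TAX|\ge c_\alpha\Phi\big)\ge e^{-C_\alpha r}.
\]
\end{enumerate}
\end{theorem}

Thus (a) cannot be improved for any $A$, $p$ or $r$, apart from a constant depending on $\alpha$. Every moment bound valid for the vector in (b) is at least $c_\alpha\Phi$. So (a) is at least as strong as \eqref{eq:HWZ}, its Bennett-type refinement, and the off-diagonal part of Zhou's sub-gaussian inequality \cite{Zhou19}, all at once. Section~\ref{sec:app} shows that it can be much stronger.

\subsection{Moments and tails for arbitrary distributions}

Events of very small probability may dominate a moment without affecting a quantile, so tail estimates need a truncation. Given $\Lambda\subset V$ and a symmetric set $\Gamma\subset V\times V$, let $A^{\Lambda,\Gamma}$ be obtained from $A$ by setting to zero the rows and columns in $\Lambda$ and the entries in $\Gamma$. Put
\[
\Theta_r(A,p):=\inf\Big\{\Phi_r(A^{\Lambda,\Gamma},p):\ \sum_{i\in\Lambda}p_i+\sum_{(i,j)\in\Gamma}p_ip_j\le e^{-r}\Big\}.
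\]
This is always finite, since $\Lambda$ can be the complement of a large finite set.

\begin{theorem}\label{thm:all}
Let $X_1,\dots,X_n$ be independent, let $\pi_{il}:=\Prob(4^l<|X_i|\le4^{l+1})$, and let $r\ge2$.
\begin{enumerate}
\item[(a)] If the $X_i$ are centered, then
\[
c\,\Phi_r(\widehat A,\pi)\le\|X^TAX\|_r\le C\,\Phi_r(\widehat A,\pi).
\]
\item[(b)] If the $X_i$ are symmetric, with no integrability assumed, and $\Theta:=\Theta_r(\widehat A,\pi)$, then
\[
\Prob\big(|X^TAX|>C\Theta\big)\le Ce^{-r}\qquad\text{and}\qquad\Prob\big(|X^TAX|\ge c\,\Theta\big)\ge e^{-Cr}.
\]
\end{enumerate}
The constants do not depend on the distributions.
\end{theorem}

\noindent\textbf{Organization:} Section~\ref{sec:old} compares these results with earlier work. Section~\ref{sec:app} evaluates the formula for sign matrices, and Section~\ref{sec:general} removes the assumptions on the diagonal and the means. Theorem~\ref{thm:signs} is proved in Section~\ref{sec:proof1}, Theorems~\ref{thm:alpha} and~\ref{thm:all} in Section~\ref{sec:proof2}, and the corollaries in Section~\ref{sec:proof3}. The classical tools are stated in Appendix~\ref{app}.

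\section{Previous results and comparison}\label{sec:old}

\paragraph{Quadratic forms for sparse random vectors.}
Gin\'e, Lata{\l}a and Zinn \cite{GLZ} proved a Bernstein-type inequality for canonical $U$-statistics, which covers bounded sparse variables. Zhou \cite{Zhou19} treated sparse sub-gaussian vectors. The bound \eqref{eq:HWZ} was sharpened for $\alpha\le1$ by Dai, He, Wang and Zhu \cite{DHWZ25}, and extended to polynomials by Dai and Wang \cite{DW26}. The paper \cite{DHWZ25} asks for lower bounds, and for upper bounds that recover the sharp dense estimates when $1\le\alpha\le2$. Theorem~\ref{thm:alpha} provides both for the off-diagonal form.

For $\alpha>1$, the strongest Bennett-type bound we know is in \cite{DHWZ26}, which covers chaoses of every order. For $|X_i|\le1$ and $\E X_i^2\le p_i$, its quadratic case reads
\begin{equation}\label{eq:DHWZ}
\|X^TAX\|_r\lesssim\frac{r^2M}{(1+\log(r/\gamma))^2}\qquad\text{for }r\ge\max\{2,e\gamma\}.
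\end{equation}
Here $M=\max|a_{ij}|$, and $\gamma$ is the largest of
\[
M^{-2}\max_i\sum_ja_{ij}^2p_j,\qquad \big(\|(a_{ij}\sqrt{p_ip_j})\|_F/M\big)^{2/3},\qquad \|(a_{ij}\sqrt{p_ip_j})\|/M.
\]
These bounds are easier to evaluate than $\Phi_r$. Section~\ref{sec:app} shows that they do not always have the right order.

\paragraph{Two-sided estimates.}
For sums of arbitrary independent symmetric variables, the moments were determined by Lata{\l}a \cite{Lat97} and the tails by Hitczenko and Montgomery-Smith \cite{HM01}. Theorem~\ref{thm:all} is a counterpart of those results in degree two.

The earlier two-sided estimates for chaoses that we know, with constants independent of $r$, all restrict the distributions. Log-concave tails are treated in \cite{Lat99,AL12} and log-convex tails in \cite{KL15}. Meller \cite{Mel19,Mel26} assumes $\|X_i\|_{2s}\le\kappa\|X_i\|_s$ for all $s\ge1$, and his constants depend on $\kappa$. Zhao \cite{Zhao26} extends these results to Banach spaces under the same condition. A sparse sign requires $\kappa\ge p_i^{-1/2}$, so these theorems are not uniform in the sparsity. For $\alpha\le1$, the variables in Theorem~\ref{thm:alpha}(b) have log-convex tails, and a two-sided formula for them follows from \cite{KL15}. The new range in that theorem is $\alpha>1$.

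\paragraph{Technical novelty and comparison of approaches.}
The proofs in \cite{HWZ} count multigraphs, and those in \cite{DHWZ26} compare with sparse exponential variables. We instead study the law of $\eta$ conditioned on a large value of the form. Revealing a random set of coordinates makes the total pairwise information $O(r)$. This is the pinning lemma of Montanari \cite{Mon08} and Raghavendra and Tan \cite{RT12}, which was applied to mean-field approximation in \cite{JKR}. It leads to a constraint resembling the Bethe free energy.

That constraint alone overestimates the moments, even for ordinary random signs. The missing condition is the row bound in (A3). We show that the coordinates violating it have total entropy $O(r)$ and can be absorbed in $\cO_r$. We then show that this row bound is what allows prescribed covariances to be realized. The use of the Hoffmann-J{\o}rgensen inequality to remove rare coordinates follows \cite{GLZ}, and the truncation in $\Theta_r$ is in the spirit of \cite{HM01}.

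\medskip
We do not treat chaoses of order three or more. We do not know a distribution-free formula for them.

\section{Application: sign matrices}\label{sec:app}

The term $\cF_r$ depends only on the numbers $|a_{ij}|$. When they are all equal it can be computed explicitly.

\begin{coro}\label{cor:flat}
Let $n\ge2$, $|a_{ij}|=1$ for $i\ne j$, and $p_i=p\ge1/n$. For $r\ge2$ put
\[
k:=\min\Big\{n,\ np+\frac{r}{\log(e+r/(np))}\Big\}.
\]
Then sparse signs with these weights satisfy
\[
\|\eta^TA\eta\|_r\asymp\sup_{x,y\in B_r}x^TAy+k\min\Big\{k,\ \sqrt r,\ \sqrt{k\log(en/k)}\Big\}.
\]
If moreover $\|A\|\le2\sqrt n$, $np\le r$ and $n\ge e^{4r}$, then
\begin{equation}\label{eq:example}
\|\eta^TA\eta\|_r\asymp\frac{r^{3/2}}{\log(e+r/(np))}.
\end{equation}
\end{coro}

Paley conference matrices satisfy the assumptions on $A$ in \eqref{eq:example}. In that setting $\gamma\asymp np$, and the bounds of \cite{HWZ,DHWZ26} give at best $r^2/\log^2(e+r/(np))$. When $np\asymp r\asymp\log n$, for example, they give $(\log n)^2$, while the true order is $(\log n)^{3/2}$.

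The example also explains why a new term is needed. For log-concave tails, the role of $\cF_r$ is played by a weighted sum of Euclidean row norms \cite{Lat99}. Its natural analogue here is $\sup_{x\in B_r}\sum_ix_i(\sum_ja_{ij}^2p_j)^{1/2}$. When $np=1$ this is only $O(r/\log r)$.

\section{Generalization to general matrices and non-centered vectors}\label{sec:general}

\begin{coro}\label{cor:general}
Let $r\ge2$, and let $A$ be any symmetric matrix, with off-diagonal part $A_0$. Let $Y_1,\dots,Y_n$ be independent, with $Y_i$ and $a_{ii}Y_i^2$ in $L_r$. Let $\pi$ be the weights of Theorem~\ref{thm:all} for $X_i:=Y_i-\E Y_i$, and put
\[
g_i:=a_{ii}(Y_i^2-\E Y_i^2)+2X_i\sum_{j\ne i}a_{ij}\E Y_j .
\]
Then, with independent random signs $\varepsilon_i$,
\[
\|Y^TAY-\E Y^TAY\|_r\asymp\Phi_r(\widehat{A_0},\pi)+\inf\Big\{t>0:\sum_i\log\E|1+\varepsilon_ig_i/t|^r\le r\Big\}.
\]
\end{coro}

A non-symmetric matrix is handled by passing to $(A+A^T)/2$.

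\section{Proof of Theorem \ref{thm:signs}}\label{sec:proof1}

In this section $V$ is finite, and $P$ is the law of $\eta$ or of a subvector of $\eta$. Let $\eta'$ be an independent copy of $\eta$, and put
\[
S:=\eta^TA\eta,\qquad \wS:=\eta^TA\eta',\qquad S_U:=\sum_{i,j\in U}a_{ij}\eta_i\eta_j\quad(U\subset V).
\]
By decoupling \eqref{eq:dec}, $\|S\|_s\asymp\|\wS\|_s$ for $s\ge1$. By Jensen's inequality, $\|S_U\|_s\le\|S\|_s$. Vectors indexed by a subset of $V$ are extended by zero. The set $B_r$ is convex, and it is preserved when coordinates change sign or decrease in absolute value. We use the properties \eqref{eq:psi1}--\eqref{eq:psi3} of $\psi$ freely.

\subsection{Entropy estimates and linear forms}

\begin{lemma}\label{lem:means}
\begin{enumerate}
\item[(a)] Let $\mu,\nu$ be probability measures and $b\ge1$. If $\E_\mu f=0$, $|f|\le b$ and $\E_\mu f^2\le w$, then $\psi(\E_\nu f,w)\le2bD(\nu\|\mu)$.
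\item[(b)] Suppose $d\nu/dP\le Me^\rho$ with $M,\rho\ge1$. Then the vectors $(\E_\nu\eta_i)_i$ and $\big((\nu(\eta_i\ne0)-p_i)_+\big)_i$ belong to $2MB_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For real $\theta$, the variational formula for entropy and Bennett's bound give
\[
\theta\E_\nu f\le D(\nu\|\mu)+\log\E_\mu e^{\theta f}\le D(\nu\|\mu)+\frac w{b^2}\big(e^{b|\theta|}-1-b|\theta|\big).
\]
Optimize over $\theta$ and use $(1+u)\log(1+u)-u\ge\frac u2\log(1+u)$ for $u\ge0$.

(b) Since $P$ is a product measure, the marginals satisfy
\[
\sum_iD(\nu_i\|P_i)\le D(\nu\|P)\le\rho+\log M\le M\rho.
\]
Apply (a) to $\eta_i$ and to $|\eta_i|-p_i$. It shows that each of the two vectors $x$ has $\sum_i\psi(x_i,p_i)\le2M\rho$. Also $|x_i|\le\nu(\eta_i\ne0)\le\min\{1,Me^\rho p_i\}$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $r\ge2$, and let $\nu$ be a product measure with $d\nu_i/dP_i\le e^{3r}$ for all $i$ and $D(\nu\|P)\le8r$. Then $f:=d\nu/dP$ satisfies $\E_Pf^{1+\gamma}\le C$ for $0<\gamma\le4/r$. In particular, $\|f\|_{r'}\le C$.
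\end{lemma}

\begin{proof}
Put $H(y):=y\log y-y+1$. Comparing second derivatives gives, for $y\ge0$,
\[
y^{1+\gamma}\le1+(1+\gamma)(y-1)+\gamma(1+\gamma)\max\{1,y\}^\gamma H(y).
\]
Hence $\E_P(d\nu_i/dP_i)^{1+\gamma}\le1+3\gamma e^{12}D(\nu_i\|P_i)$. Multiply over $i$. The last claim follows from $r'-1\le2/r$.
\end{proof}

Let $P_w$ be the law of sparse signs with weights $w$. For $v\in[-1,1]^V$, define the \emph{planted law} $P_{w,v}$ as follows. Independently for each $j$, the $j$-th coordinate is set to $\sgn v_j$ with probability $|v_j|$, and is otherwise drawn from $P_w$. This law has mean $v$. The density of its $j$-th marginal with respect to $P_w$ is $1-|v_j|+2|v_j|/w_j$ at $\sgn v_j$, and $1-|v_j|$ elsewhere. We have $H(1+u)\le u\log(1+u)$ for $u\ge0$, and $H(1-|v_j|)\le v_j^2\le2\psi(v_j,w_j)$. Therefore
\begin{equation}\label{eq:plant}
D(P_{w,v}\|P_w)\le4\sum_j\psi(v_j,w_j).
\end{equation}
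If $x\in B_{2r}$, then Lemma~\ref{lem:product} applies to $P_{p,x}$. By H\"older's inequality,
\begin{equation}\label{eq:linlow}
\langle b,x\rangle\le C\|\langle b,\eta\rangle\|_r\qquad\text{for all }x\in B_{2r},\ b\in\R^V .
\end{equation}

\begin{lemma}\label{lem:linear}
For $r\ge2$ and $b\in\R^V$,
\[
\|\langle b,\eta\rangle\|_r\asymp\sup_{x\in B_r}\langle b,x\rangle+\Big(\sum_jp_j|b_j|^r\Big)^{1/r}.
\]
Consequently,
\begin{equation}\label{eq:R}
\cR_r\asymp\wR_r:=\Big(\sum_ip_i\|\langle a_i,\eta\rangle\|_r^r\Big)^{1/r}\le\|\wS\|_r .
\end{equation}
\end{lemma}

\begin{proof}
Write $L:=\langle b,\eta\rangle$ and $\ell:=(\sum_jp_j|b_j|^r)^{1/r}$. Averaging over the signs first gives
\begin{equation}\label{eq:cotype}
\E|L|^r\ge\E\Big(\sum_jb_j^2\eta_j^2\Big)^{r/2}\ge\ell^r .
\end{equation}
Together with \eqref{eq:linlow}, this proves the lower bound.

By \eqref{eq:HJ2} and then \eqref{eq:HJ}, both with $s=r/2$, we have $\|L\|_r\le C(t_0+\ell)$, where $t_0$ is the quantile of $|L|$ at level $(8\cdot3^{r/2})^{-1}$. If $0<t<t_0$, then $\Prob(L>t)\ge e^{-r}/16$. By Lemma~\ref{lem:means}(b), the mean of $\eta$ given $\{L>t\}$ lies in $32B_r$. Hence $t\le32\sup_{x\in B_r}\langle b,x\rangle$, which proves the upper bound.

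The inequality in \eqref{eq:R} is \eqref{eq:cotype} applied conditionally on $\eta'$.
\end{proof}

\subsection{The upper bound}

We begin with three lemmas. The first says that moments grow regularly unless $\wR_r$ dominates.

\begin{lemma}\label{lem:double}
If $s\ge1$ and $2s\le r$, then $\|S\|_{2s}\le C_0(\|S\|_s+\wR_r)$, where $C_0\ge1$ is universal.
\end{lemma}

\begin{proof}
It suffices to treat $\wS$. Apply \eqref{eq:HJ2} conditionally on $\eta$, and then take the $L_{2s}$ norm in $\eta$. This gives
\[
\|\wS\|_{2s}\le C\big\|\,\|\wS\|_{L_s(\eta')}\big\|_{2s}+C\big\|\max_j|\eta'_j\langle a_j,\eta\rangle|\big\|_{2s}.
\]
Next apply \eqref{eq:HJ2} to $\sum_i\eta_i\langle a_i,\eta'\rangle$, viewed as a sum with values in $L_s(\eta')$. It bounds the first term by
\[
C\|\wS\|_s+C\big\|\max_i|\eta_i|\,\|\langle a_i,\eta'\rangle\|_s\big\|_{2s}.
\]
Since $2s\le r$, both maxima have $L_{2s}$ norm at most $\wR_r$.
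\end{proof}

The next lemma is the version of the pinning lemma \cite{Mon08,RT12} that we need.

\begin{lemma}\label{lem:pin}
Let $\eta$ have a law $Q\ll P$. There is $\tau\in[0,1/2]$ with the following property. If $T\subset V$ is independent of $\eta$ and contains each index independently with probability $\tau$, then
\[
\E_T\sum_{i,j\notin T,\ i\ne j}I(\eta_i;\eta_j\mid\eta_T)\le3D(Q\|P).
\]
\end{lemma}

\begin{proof}
Let $\mathcal K(T)$ be the relative entropy of the $T$-marginal of $Q$ with respect to $P$. Since $P$ is a product measure, distinct $i,j\notin T$ satisfy
\[
\mathcal K(T\cup\{i,j\})-\mathcal K(T\cup\{i\})-\mathcal K(T\cup\{j\})+\mathcal K(T)=I(\eta_i;\eta_j\mid\eta_T).
\]
The polynomial $k(\tau):=\E_T\mathcal K(T)$ has $k(0)=0$, $k'(0)\ge0$ and $k(1)=D(Q\|P)$. Moreover,
\[
k''(\tau)=\sum_{i\ne j}\E_T\,I(\eta_i;\eta_j\mid\eta_{T\setminus\{i,j\}})\ge0.
\]
By Taylor's formula,
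\[
k(1)\ge\int_0^{1/2}(1-\tau)k''(\tau)\,d\tau\ge\frac38\min_{[0,1/2]}k''.
\]
The sum in the statement has expectation $(1-\tau)^2k''(\tau)$, so we take $\tau$ to be a minimizer.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $\rho\ge2$, $\kappa\ge1$ and $p_i\le q_i\le1$. Let $z$ be symmetric with zero diagonal, and put $h_i:=\sum_j\psi(z_{ij},q_iq_j)$. Suppose that
\[
q-p\in\kappa B_\rho,\qquad z_i\in\kappa q_iB_\rho,\qquad h_i\le q_i\log(e/q_i)\ \text{ for all }i,\qquad\sum_ih_i\le\kappa\rho .
\]
Then $\sum_{i,j}a_{ij}z_{ij}\le(1+\kappa)^2\cF_\rho$.
\end{lemma}

\begin{proof}
Put $q_i':=\max\{p_i,(q_i-p_i)/\kappa\}$ and $z':=z/(1+\kappa)^2$. Condition (A1) for $q'$ follows from $(q-p)/\kappa\in B_\rho$. Since $q_i'\le q_i\le(1+\kappa)q_i'$, condition (A2) holds, and
\[
\psi(z'_{ij},q_i'q_j')\le(1+\kappa)^{-2}\psi(z_{ij},q_iq_j).
\]
This gives (A3). So $(q',z')$ is $\rho$-admissible.
\end{proof}

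\begin{prop}\label{prop:upper}
There is a universal constant $K_2\ge2$ such that, if $s\ge1$ and $\|S\|_{2s}\le2C_0\|S\|_s$, then
\[
\|S\|_s\le C(\cO_{K_2s}+\cF_{K_2s}).
\]
\end{prop}

\begin{proof}
Put $\Delta:=\|S\|_s$ and assume $\Delta>0$.

\medskip
\noindent\textbf{Step 1. (Condition on a large value).}
We apply the Paley--Zygmund inequality, replacing $A$ by $-A$ if necessary. It shows that $\Prob(S\ge\Delta/2)\ge e^{-K_0s}$ for a universal $K_0$. Let $Q$ be the law of $\eta$ conditioned on this event. Then $dQ/dP\le e^{K_0s}$ and $\E_QS\ge\Delta/2$.

We will use the following bound twice. If $d\nu/dP\le e^{Ls}$, then for every set $U$ of coordinates on which $\nu$ is defined,
\begin{equation}\label{eq:L2}
\|S_U\|_{L_2(\nu)}\le\|S_U\|_{L_{2s}(\nu)}\le e^{L/2}\|S\|_{2s}\le2C_0e^{L/2}\Delta .
\end{equation}

\medskip
\noindent\textbf{Step 2. (Reveal a random set of coordinates).}
Take $T$ from Lemma~\ref{lem:pin}. Put $U:=V\setminus T$, and let $\nu$ be the conditional law of $\eta_U$ under $Q$ given $(T,\eta_T)$. The random variable $\E_\nu S_U$ has mean $(1-\tau)^2\E_QS\ge\Delta/8$. By \eqref{eq:L2}, its second moment is at most $C\Delta^2$. Hence $\E_\nu S_U\ge\Delta/16$ with probability at least a universal $c_0>0$.

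Let $g_T$ be the density of the $T$-marginal of $Q$. Then $d\nu/dP\le e^{K_0s}/g_T(\eta_T)$, and $Q(g_T(\eta_T)<u)\le u$ for all $u>0$. By Lemma~\ref{lem:pin}, the sum of the pairwise mutual informations under $\nu$ has mean at most $3K_0s$. We discard two events of probability at most $c_0/4$ each. This leaves a fixed $U$ and a fixed $\nu$ such that
\begin{equation}\label{eq:nu}
\E_\nu S_U\ge\frac\Delta{16},\qquad\frac{d\nu}{dP}\le e^\rho,\qquad\sum_{i,j\in U,\ i\ne j}I_\nu(\eta_i;\eta_j)\le\rho .
\end{equation}
Here $\rho=K_1s$, and $K_1\ge2$ is universal.

\medskip
\noindent\textbf{Step 3. (Means and covariances).}
For distinct $i,j\in U$, define
\[
m_i:=\E_\nu\eta_i,\qquad q_i:=\max\{p_i,\nu(\eta_i\ne0)\},\qquad z_{ij}:=\operatorname{Cov}_\nu(\eta_i,\eta_j).
\]
All other entries of $z$ are zero, and $q_i:=p_i$ outside $U$. By Lemma~\ref{lem:means}(b), both $m$ and $q-p$ lie in $2B_\rho$.

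Under the product of the marginals of $\nu$, the function $(\eta_i-m_i)(\eta_j-m_j)$ is centered, is bounded by $4$, and has variance at most $q_iq_j$. Lemma~\ref{lem:means}(a) gives $\psi(z_{ij},q_iq_j)\le8I_\nu(\eta_i;\eta_j)$. Thus $h_i:=\sum_j\psi(z_{ij},q_iq_j)$ satisfies $\sum_ih_i\le8\rho$.

Fix $i\in U$. For $\sigma=\pm1$ let $w_\sigma:=\nu(\eta_i=\sigma)$. If $w_\sigma>0$, let $m^\sigma$ be the mean of $\eta_{U\setminus\{i\}}$ given $\eta_i=\sigma$. This conditional law has density at most $e^\rho p_i/(2w_\sigma)$. By Lemma~\ref{lem:means}(b),
\[
w_\sigma m^\sigma\in2\max\{w_\sigma,p_i/2\}B_\rho\subset2q_iB_\rho .
\]
Since $z_{ij}=\sum_\sigma\sigma w_\sigma(m_j^\sigma-m_j)$ for $j\ne i$, we obtain $z_i\in6q_iB_\rho$.

Let $H:=\{i\in U:h_i>q_i\log(e/q_i)\}$. Lemma~\ref{lem:scale} with $\kappa=8$ applies to $z$ after the rows and columns in $H$ are set to zero. Therefore
\begin{equation}\label{eq:light}
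\E_\nu S_{U\setminus H}=\sum_{i,j\in U\setminus H}a_{ij}(m_im_j+z_{ij})\le4\cO_\rho+81\cF_\rho .
\end{equation}

\medskip
\noindent\textbf{Step 4. (The coordinates in $H$).}
By the definition of $H$, we have $\sum_{i\in H}q_i\log(e/q_i)\le8\rho$. Also $q_i\log(q_i/p_i)\le q_i+\psi(q_i-p_i,p_i)$, and $\sum_i\psi(q_i-p_i,p_i)\le4\rho$. Hence
\[
\E_\nu\sum_{i\in H}|\eta_i|\log(e/p_i)\le\sum_{i\in H}q_i\big(\log(e/q_i)+\log(q_i/p_i)\big)\le20\rho .
\]
Fix $\epsilon\in(0,1)$ and put $\rho':=20\rho/\epsilon$. Let $g$ be the density of the $H$-marginal of $\nu$. The event
\[
\mathcal G:=\Big\{\sum_{i\in H}|\eta_i|\log(e/p_i)\le\rho',\ \ g(\eta_H)\ge\epsilon\Big\}
\]
depends only on $\eta_H$, and $\nu(\mathcal G^c)\le2\epsilon$.

On $\mathcal G$ we have $\eta_H\in B_{\rho'}$. Indeed, $\psi(1,p_i)\le\log(e/p_i)$, and $p_i\ge e^{-\rho'}$ whenever $i\in H$ and $\eta_i\ne0$. On $\mathcal G$, the conditional law of $\eta_{U\setminus H}$ given $\eta_H$ has density at most $e^\rho/\epsilon$, so its mean lies in $(2/\epsilon)B_\rho$. Now
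\[
S_U-S_{U\setminus H}=\eta_H^TA\eta_H+2\eta_H^TA\eta_{U\setminus H}.
\]
On $\mathcal G$ we condition on $\eta_H$. On $\mathcal G^c$ we use the Cauchy--Schwarz inequality and \eqref{eq:L2}. This gives
\[
\E_\nu(S_U-S_{U\setminus H})\le(1+4/\epsilon)\cO_{\rho'}+C\sqrt\epsilon\,\Delta .
\]
Choose a universal $\epsilon$ for which the last term is at most $\Delta/32$. The quantities $\cO_\rho$ and $\cF_\rho$ are nondecreasing in $\rho$. So \eqref{eq:nu} and \eqref{eq:light} prove the claim for any $K_2\ge20K_1/\epsilon$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:signs}]
Take $K_2$ to be a power of $2$. If $r\ge K_2$, put $s:=r/K_2$. Otherwise choose $s=r/2^k\in[1,2)$ with $k$ an integer. In both cases $2s\le r$, and at most $\log_2K_2$ applications of Lemma~\ref{lem:double} give
\[
\|S\|_r\le C(\|S\|_s+\wR_r).
\]
If $\|S\|_s\le\wR_r$, we are done by \eqref{eq:R}. Otherwise $\|S\|_{2s}\le2C_0\|S\|_s$ by Lemma~\ref{lem:double}, and Proposition~\ref{prop:upper} applies. This finishes the proof when $K_2s=r$.

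In the remaining case $\rho:=K_2s<2K_2$, so $B_\rho\subset\kappa B_r$ with $\kappa:=e^{2K_2}$. Hence $\cO_\rho\le\kappa^2\cO_r$. A $\rho$-admissible pair has $q-p\in B_\rho$, since $\psi(q_i-p_i,p_i)\le q_i\log(q_i/p_i)$. Lemma~\ref{lem:scale} then gives $\cF_\rho\le(1+\kappa)^2\cF_r$.
\end{proof}

\subsection{The lower bound}

We have $\cR_r\lesssim\|\wS\|_r$ by \eqref{eq:R}. For $x,y\in B_r$, the number $x^TAy$ is the mean of $\wS$ under $P_{p,x}\otimes P_{p,y}$. Hence $\cO_r\lesssim\|\wS\|_r$ by Lemma~\ref{lem:product} and H\"older's inequality.

It remains to prove $\sum a_{ij}z_{ij}\lesssim\|\wS\|_r$ for an $r$-admissible pair $(q,z)$. We may assume $a_{ij}z_{ij}\ge0$ for all $i,j$, since admissibility is preserved when $z_{ij}$ is replaced by $\sgn(a_{ij})|z_{ij}|$.

\medskip
\noindent\textbf{Step 1. (Test vectors).}
Let $Y$ have law $P_q$. Write $\E_q$ for expectation under $P_q$, and put $f:=dP_q/dP$. By (A1), Lemma~\ref{lem:product} applies to $f$. Define the norm
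\[
N(\xi):=\inf\Big\{t>0:\sum_i\psi(\xi_i/t,p_i)\le r\Big\}.
\]
It is monotone in each $|\xi_i|$, and by convexity $N(\xi)\le1+r^{-1}\sum_i\psi(\xi_i,p_i)$.

A \emph{test vector} is a function $\xi=\xi(Y)$ with $|\xi_i|\le\min\{1,e^{2r}p_i\}$ for all $i$. It satisfies $\xi/(1+N(\xi))\in B_{2r}$. The function $G(y):=\|\langle Ay,\eta\rangle\|_r$ has $L_r(P)$ norm $\|\wS\|_r$. By \eqref{eq:linlow} and H\"older's inequality,
\begin{equation}\label{eq:test}
\E_q\langle AY,\xi\rangle\le C\,\E_q\big[G(Y)(1+N(\xi))\big]\le C\|\wS\|_r\,\big\|f\,(1+N(\xi))\big\|_{L_{r'}(P)} .
\end{equation}
We construct two test vectors for which the last factor is bounded.

Put
\[
u_{ij}:=z_{ij}/q_i,\qquad\beta_i:=\sum_ja_{ij}u_{ij},\qquad L_i:=h_i/q_i=\sum_j\psi(u_{ij},q_j).
\]
Then $\sum a_{ij}z_{ij}=\sum_iq_i\beta_i$. By (A2) and (A3), $L_i\le\min\{r,\log(e/q_i)\}$. We ignore the rows with $\beta_i=0$. For the other rows, let
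\[
J_i:=\begin{cases}V,&\text{if }L_i\le1,\\ \{j:|a_{ij}|\ge2^{-10}\beta_i\},&\text{if }L_i>1.\end{cases}
\]
Let $V_1$ be the set of rows with $\sum_{j\in J_i}a_{ij}u_{ij}\ge\beta_i/2$, and let $V_2$ be the set of remaining rows. Note that $L_i>1$ for $i\in V_2$.

\medskip
\noindent\textbf{Step 2. (Rows in $V_1$: a linear test).}
Put $\zeta_i:=\sum_{j\in J_i}(z_{ij}/q_j)Y_j$ for $i\in V_1$, and $\zeta_i:=0$ otherwise. We first claim that
\begin{equation}\label{eq:zeta}
\E_q\psi(\zeta_i,q_i)\le2h_i\qquad\text{and}\qquad\E_q|\zeta_i|\le2^{10}q_i .
\end{equation}
The first bound follows from \eqref{eq:psi3} and $q_j\psi(z_{ij}/q_j,q_i)=\psi(z_{ij},q_iq_j)$. If $L_i\le1$, then $\E_q|\zeta_i|\le q_i+2h_i/\log2\le4q_i$. If $L_i>1$, then $\E_q|\zeta_i|\le q_i\sum_{j\in J_i}|u_{ij}|\le2^{10}q_i$ by the definition of $J_i$.

By \eqref{eq:psi2}, \eqref{eq:zeta}, (A1) and (A3), we get $\E_q\sum_i\psi(\zeta_i,p_i)\le Cr$. Hence $\E_qN(\zeta)\le C$. The vector $\zeta$ is a sum of independent symmetric vectors, one for each $j$. By (A2) and the symmetry of $z$, each of them lies in $B_r$, and so has $N$-norm at most $1$. Two applications of \eqref{eq:HJ2} give $\E_qN(\zeta)^4\le C$.

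Let $t_i:=\min\{1,e^rp_i\}$ and $M:=2^{11}+1$. Let $\chi_i$ be the nearest-point projection of $\R$ onto $[-Mt_i,Mt_i]$. Then $\xi_i:=\chi_i(\zeta_i)/M$ defines a test vector with $N(\xi)\le N(\zeta)$. With $\gamma:=r'-1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:product} give
\[
\E_P\big[f(1+N(\xi))\big]^{r'}=\E_q\big[f^\gamma(1+N(\xi))^{r'}\big]\le\big(\E_Pf^{1+2\gamma}\big)^{1/2}\big(\E_q(1+N(\zeta))^4\big)^{1/2}\le C .
\]

Now fix $i\in V_1$ and $j\in J_i$. Write $\zeta_i=\zeta'+bY_j$, where $b:=z_{ij}/q_j$ and $\zeta'$ is independent of $Y_j$. Then $|b|\le t_i$ by (A2), and $\E_q|\zeta'|\le\E_q|\zeta_i|\le2^{10}t_i$. So with probability at least $1/2$, both $\zeta'+b$ and $\zeta'-b$ lie in $[-Mt_i,Mt_i]$. Since $\chi_i$ is nondecreasing, the number
\[
\E_q[Y_j\chi_i(\zeta_i)]=\frac{q_j}2\,\E_q\big[\chi_i(\zeta'+b)-\chi_i(\zeta'-b)\big]
\]
has the sign of $z_{ij}$ and absolute value at least $|z_{ij}|/2$. For $j\notin J_i$ this expectation vanishes. Therefore
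\[
\E_q\langle AY,\xi\rangle\ge\frac1{4M}\sum_{i\in V_1}q_i\beta_i,
\]
and \eqref{eq:test} gives $\sum_{i\in V_1}q_i\beta_i\lesssim\|\wS\|_r$.

\medskip
\noindent\textbf{Step 3. (Rows in $V_2$: a likelihood-ratio test).}
Fix $i\in V_2$. Let $v_j:=u_{ij}\one(j\notin J_i)/32$ and $\nu_i:=P_{q,v}$, and put $m:=\sum_ja_{ij}v_j$. Then $m\ge\beta_i/64$.

Under $\nu_i$, the planted coordinates contribute $\sum_j|a_{ij}|\theta_j$ to $(AY)_i$, where the $\theta_j\sim\mathrm{Ber}(|v_j|)$ are independent. This sum has mean $m$ and variance at most $2^{-10}\beta_im\le m^2/16$. So it is at least $m/2$ with probability at least $3/4$. Given the $\theta_j$, the contribution of the other coordinates is symmetric. Hence
\[
\nu_i\big((AY)_i\ge\beta_i/128\big)\ge3/8 .
\]

By \eqref{eq:plant}, $D(\nu_i\|P_q)\le L_i/8$. Also $|u_{ij}|\log(q_j/p_j)\le q_j\log(q_j/p_j)+\psi(u_{ij},p_j)$. So (A1) and (A2) give
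\[
D(\nu_i\|P)\le D(\nu_i\|P_q)+\sum_j(q_j+|u_{ij}|)\log(q_j/p_j)\le4r .
\]
For any $\nu\ll\mu$ we have $\E_\nu(\log\frac{d\nu}{d\mu})_+\le D(\nu\|\mu)+1$. Put $w_i:=d\nu_i/dP_q$. Two applications of Markov's inequality, each losing probability $1/8$, show that the event
\[
\mathcal E_i:=\big\{(AY)_i\ge\beta_i/128,\quad w_i\le e^{L_i+8},\quad fw_i\le e^{36r}\big\}
\]
has $\nu_i(\mathcal E_i)\ge1/8$.

Define $\xi_i:=e^{-9}q_iw_i\one(\mathcal E_i)$ for $i\in V_2$, and $\xi_i:=0$ otherwise. Then $0\le\xi_i\le q_ie^{L_i-1}$. This is at most $1$ because $L_i\le\log(e/q_i)$, and at most $e^{2r}p_i$ because $L_i\le r$. So $\xi$ is a test vector, and
\[
\E_q\langle AY,\xi\rangle=e^{-9}\sum_{i\in V_2}q_i\,\E_{\nu_i}\big[(AY)_i\one(\mathcal E_i)\big]\ge c\sum_{i\in V_2}q_i\beta_i .
\]
Since $L_i>1$, we have $1+\xi_i/p_i\le e^{L_i}q_i/p_i$. Thus
\[
f\,\psi(\xi_i,p_i)\le\big(h_i+q_i\log(q_i/p_i)\big)\,fw_i\one(\mathcal E_i).
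\]
The function $fw_i\one(\mathcal E_i)$ is bounded by $e^{36r}$ and has $P$-integral at most $1$. Its $L_{r'}(P)$ norm is therefore at most $e^{36}$. Summing over $i$ and using (A1) and (A3), we get
\[
\big\|f(1+N(\xi))\big\|_{L_{r'}(P)}\le2\|f\|_{r'}+2e^{36}\le C .
\]
Now \eqref{eq:test} gives $\sum_{i\in V_2}q_i\beta_i\lesssim\|\wS\|_r$. Together with Step 2, this completes the proof of Theorem~\ref{thm:signs}.\qed

\section{Proofs of Theorem \ref{thm:alpha} and Theorem \ref{thm:all}}\label{sec:proof2}

The inequalities \eqref{eq:R} and \eqref{eq:cotype} and Lemma~\ref{lem:double} extend to countable $V$ with summable weights, by passing to the limit along finite subsets.

Given weights $\pi$, let $\eta=(\eta_{il})$ be the corresponding sparse signs, and put
\[
\widehat X_i:=\sum_l4^l\eta_{il},\qquad M_i:=\max_l4^l|\eta_{il}|.
\]
The $\widehat X_i$ are independent and symmetric, and
\begin{equation}\label{eq:levels}
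\widehat X^TA\widehat X=\eta^T\widehat A\eta,\qquad\tfrac23M_i\le|\widehat X_i|\le\tfrac43M_i .
\end{equation}
We also use the standard symmetrization inequality: multiplying independent centered summands by independent random signs changes the $L_r$ norm of their sum by a factor of at most $2$.

\subsection{Proof of Theorem \ref{thm:all}}

Let $u:=\Prob(|X_i|>4^l)$. Then
\[
\Prob(M_i\ge4^l)=1-\prod_{m\ge l}(1-\pi_{im})\in[u/2,\,u].
\]
With \eqref{eq:levels}, this gives for all $t>0$
\[
\Prob(|\widehat X_i|>t)\le\Prob(2|X_i|>t),\qquad\Prob(|X_i|>t)\le2\,\Prob(6|\widehat X_i|>t).
\]
If $X$ is symmetric, Lemma~\ref{lem:compare} shows that $X^TAX$ and $\eta^T\widehat A\eta$ have comparable tails, and hence comparable moments. If $X$ is only centered, we first decouple and symmetrize each of the two copies. Part (a) now follows from Theorem~\ref{thm:signs}.

For (b), it suffices to treat sparse signs with summable weights. We return to the notation $A,p,S,\wS$ of Section~\ref{sec:proof1}. For $\Lambda,\Gamma$ as in the definition of $\Theta_r$, we have $\Prob(S\ne\eta^TA^{\Lambda,\Gamma}\eta)\le e^{-r}$. Theorem~\ref{thm:signs} and Markov's inequality give $\Prob(|S|>C\Theta_r)\le2e^{-r}$.

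For the lower bound, let $\epsilon:=e^{-K_3r}$, where $K_3$ is a large universal constant. We prove that for $t>0$,
\begin{equation}\label{eq:claim}
\Prob(|\wS|>t)\le\epsilon\quad\Longrightarrow\quad\Theta_r\le Ct .
\end{equation}
If $\Theta_r>0$, we apply this with $t$ a small multiple of $\Theta_r$ and conclude by \eqref{eq:dec}. If $\Theta_r=0$, there is nothing to prove.

\medskip
\noindent\textbf{Step 1. (Delete large rows).}
We use repeatedly that a union of independent events with probabilities $w_i$ has probability at least $\frac12\min\{1,\sum w_i\}$. Let
\[
\Lambda:=\big\{i:\Prob(|\langle a_i,\eta'\rangle|>t)>\sqrt\epsilon\big\}.
\]
Condition on the support of $\eta$. If it meets $\Lambda$, then $|\wS|>t$ with conditional probability at least $\sqrt\epsilon/2$, by \eqref{eq:levy}. Hence $\sum_{i\in\Lambda}p_i\le4\sqrt\epsilon$.

\medskip
\noindent\textbf{Step 2. (Delete large entries).}
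Let $\Gamma:=\{(i,j):i,j\notin\Lambda,\ |a_{ij}|>t\}$. By \eqref{eq:levy}, every $i\notin\Lambda$ satisfies $\sum_{j:(i,j)\in\Gamma}p_j\le4\sqrt\epsilon$. The count $Z:=\sum_{(i,j)\in\Gamma}|\eta_i\eta_j'|$ has mean $\mu:=\sum_\Gamma p_ip_j$. Separating pairs that share an index, we find
\[
\E Z^2\le\mu+8\sqrt\epsilon\,\mu+\mu^2\le2\mu+\mu^2.
\]
So $\Prob(Z>0)\ge\mu/(2+\mu)$. On the other hand, conditioning on both supports and using \eqref{eq:levy} twice gives $\Prob(Z>0)\le4\,\Prob(|\wS|>t)$. Hence $\mu\le16\epsilon$.

For large $K_3$, the pair $(\Lambda,\Gamma)$ is therefore allowed in the definition of $\Theta_r$. Put $A':=A^{\Lambda,\Gamma}$ and $\wS':=\eta^TA'\eta'$. Then
\begin{equation}\label{eq:small}
\Prob(|\wS'|>t)\le\epsilon+8\sqrt\epsilon+16\epsilon\le10\sqrt\epsilon .
\end{equation}

\medskip
\noindent\textbf{Step 3. (The remaining form has regular moments).}
The entries of $A'$ are bounded by $t$ and the weights are summable, so $\wS'$ has all moments. Let $b_i:=\langle a_i',\eta'\rangle$. By \eqref{eq:levy}, $\Prob(|b_i|>t)\le2\sqrt\epsilon\le(8\cdot3^r)^{-1}$. So $\|b_i\|_r\le12t$ by \eqref{eq:HJ}. By \eqref{eq:HJ2} and \eqref{eq:cotype},
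\[
\|b_i\|_{2r}\le C\Big(\|b_i\|_r+\Big(t^r\sum_jp_j|a_{ij}'|^r\Big)^{1/(2r)}\Big)\le C\sqrt{t\|b_i\|_r}\,.
\]
For the matrix $A'$, this and \eqref{eq:R} give
\[
\wR_{2r}\le C(t\wR_r)^{1/2}\le C(t+\|\wS'\|_r).
\]
Lemma~\ref{lem:double} now yields $\|\wS'\|_{2r}\le C(\|\wS'\|_r+t)$.

Suppose that $\|\wS'\|_r>2t$. Then the Paley--Zygmund inequality gives $\Prob(|\wS'|>t)\ge C^{-r}$, where $C$ does not depend on $K_3$. This contradicts \eqref{eq:small} when $K_3$ is large. Hence $\|\wS'\|_r\le2t$, and Theorem~\ref{thm:signs} gives $\Phi_r(A',p)\le Ct$. This proves \eqref{eq:claim}.\qed

\subsection{Proof of Theorem \ref{thm:alpha}}

Let $\widehat X$ be built from $\pi^\alpha$. By Theorem~\ref{thm:signs}, $\|\widehat X^TA\widehat X\|_r\asymp\Phi$.

(a) We may assume $K=1$. By decoupling and symmetrization, it suffices to show that
\begin{equation}\label{eq:dom}
\|\langle b,X\rangle\|_r\le C\|\langle b,\widehat X\rangle\|_r
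\end{equation}
for symmetric $X\in\mathcal S_\alpha(p,1)$ and all $b$, and to apply this to each of the two copies.

Write $X_i=Y_i+Z_i$ with $Y_i:=X_i\one(|X_i|\le e)$. If $\alpha=\infty$, then $Z_i=0$. Otherwise, Markov's inequality with $s=(t/e)^\alpha$ gives $\Prob(|X_i|>t)\le p_i\exp(-(t/e)^\alpha)$ for $t\ge e$. Given $t>0$, choose $l\ge0$ with $e4^l\le\max\{t,e\}<e4^{l+1}$. Then
\[
\Prob(|Z_i|>t)\le\pi^\alpha_{il}\le\Prob(M_i\ge4^l)\le\Prob(6e|\widehat X_i|>t).
\]
Next put $Y_i^\circ:=e\sgn(Y_i)\one(U_i\le|Y_i|/e)$, where the $U_i$ are independent and uniform on $[0,1]$. Then $\E(Y_i^\circ\mid Y_i)=Y_i$ and $\Prob(Y_i^\circ\ne0)\le p_i\le\Prob(M_i\ge1)$. So $Y_i^\circ$ satisfies the same tail comparison as $Z_i$. Jensen's inequality and Lemma~\ref{lem:compare} give \eqref{eq:dom}. The tail bound follows from Markov's inequality.

(b) For $\alpha<\infty$ we have $\E|W_i|^s=\Gamma(1+s/\alpha)\le(C_\alpha s^{1/\alpha})^s$, so $X\in\mathcal S_\alpha(p,C_\alpha)$. Moreover,
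\[
\Prob(|\widehat X_i|>t)\le\sum_{l:\,4^l>3t/4}\pi^\alpha_{il}\le C_\alpha p_i\exp\big(-\tfrac12(3t/4)^\alpha\big)\le C_\alpha\Prob(C_\alpha|X_i|>t).
\]
For $\alpha=\infty$, the vectors $X$ and $\widehat X$ have the same law. By Lemma~\ref{lem:compare}, it therefore suffices to prove the lower bounds for $\widehat X$. The moment bound is already proved.

For the tail, put $\mu_i(s):=\sum_l4^{ls}\pi^\alpha_{il}$. For $s\ge1$,
\[
p_i\big(s^{1/\alpha}/(4e)\big)^s\le\mu_i(s)\le p_i(C_\alpha s^{1/\alpha})^s.
\]
For $\alpha<\infty$, the lower bound comes from the level with $4^{\alpha l}\le s<4^{\alpha(l+1)}$. The upper bound follows from $u^se^{-u^\alpha/2}\le(C_\alpha s^{1/\alpha})^s$. For $\alpha=\infty$ both are trivial. Since $p_i\ge e^{-r}$, we get $\mu_i(2r)\le C_\alpha^r\mu_i(r)^2$.

Let $b_i:=\langle a_i,\widehat X\rangle$. By \eqref{eq:HJ2} and \eqref{eq:cotype}, it follows that $\|b_i\|_{2r}\le C_\alpha\|b_i\|_r$. For the matrix $\widehat A$ we then have
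\[
\wR_{2r}^{2r}=\sum_i\mu_i(2r)\|b_i\|_{2r}^{2r}\le C_\alpha^r\Big(\sum_i\mu_i(r)\|b_i\|_r^r\Big)^2=C_\alpha^r\wR_r^{2r}.
\]
Lemma~\ref{lem:double} and \eqref{eq:R} give $\|\widehat X^TA\widehat X\|_{2r}\le C_\alpha\|\widehat X^TA\widehat X\|_r$. The Paley--Zygmund inequality finishes the proof.\qed

\section{Proofs of the corollaries}\label{sec:proof3}

\subsection{Proof of Corollary \ref{cor:flat}}

Put $\lambda:=np$, $h:=\min\{r,k\log(en/k)\}$ and $u:=\min\{1,\sqrt h/k\}$. Then $1\le\lambda\le k$ and $ku\ge1$. By Theorem~\ref{thm:signs}, the first claim follows if we show that $\cF_r\asymp k^2u$ and $\cR_r\lesssim k^2u$.

We use the inequality $\sum\psi(u_i,w_i)\ge\psi(\sum|u_i|,\sum w_i)$, which follows from joint convexity and homogeneity. For $x\in B_r$ it gives $\psi(\sum_i|x_i|,\lambda)\le r$. Hence $\sum_i|x_i|\le Ck$, and $\sum_i|x_i|\le C\sqrt{r\lambda}$ if $\lambda\ge r$. If $\lambda<r$, then $\lambda^{1/r}\le2$, so $\cR_r\lesssim k\le k^2u$. If $\lambda\ge r$, then
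\[
\cR_r\lesssim\lambda^{1/r}\sqrt{r\lambda}+\lambda^{2/r}\lesssim k\sqrt r=k^2u.
\]

Let $(q,z)$ be $r$-admissible. Since $q-p\in B_r$, the sum $s:=\sum_iq_i$ is at most $\min\{n,Ck\}$. By (A2), $Z:=\sum|z_{ij}|\le Ck^2$. By (A3) and concavity,
\[
\psi(Z,s^2)\le\min\{r,s\log(en/s)\}\le Ch.
\]
These bounds imply $Z\le Ck\sqrt h$. Therefore $\cF_r\lesssim k^2u$.

Conversely, let all $q_i$ be equal to $q:=\max\{p,k/(2n)\}$, and let $z_{ij}:=uq^2a_{ij}/2$. Then $k/2\le nq\le k$. The definition of $k$ gives $k/\lambda\le1+r$ and $k\log(k/\lambda)\le2r$, so (A1) holds. By \eqref{eq:psi2},
\[
n\psi(uq/2,p)\le ku^2/4+r/2\le r,
\]
which gives (A2). Finally,
\[
h_i\le nu^2q^2/4\le qh/(4k)\le q\log(e/q),\qquad\sum_ih_i\le k^2u^2/4\le r,
\]
so (A3) holds. Thus $\cF_r\ge n(n-1)uq^2/2\ge k^2u/16$.

Under the additional assumptions, $k\asymp r/\log(e+r/\lambda)$ and $ku\asymp\sqrt r$. Every $x\in B_r$ has $\sum_ix_i^2\le Cke^rp$. So $\cO_r\le Ckre^r/\sqrt n\le Ck$, and \eqref{eq:example} follows.\qed

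\subsection{Proof of Corollary \ref{cor:general}}

We have $Z:=Y^TAY-\E Y^TAY=Z_1+Z_2$, where $Z_1:=\sum_ig_i$ and $Z_2:=X^TA_0X$. The average of $\E(Z\mid Y_T)$ over all subsets $T\subset[n]$ equals $Z_1/2+Z_2/4$. Hence $\|2Z_1+Z_2\|_r\le4\|Z\|_r$, and therefore
\[
\|Z\|_r\asymp\|Z_1\|_r+\|Z_2\|_r.
\]
Apply Theorem~\ref{thm:all}(a) to $Z_2$. For $Z_1$, symmetrize and use Lata{\l}a's theorem \cite[Theorem 2]{Lat97}. It states that for independent symmetric $\xi_i$ and $r\ge2$,
\[
\Big\|\sum_i\xi_i\Big\|_r\asymp\inf\Big\{t>0:\sum_i\log\E|1+\xi_i/t|^r\le r\Big\}.
\]
This completes the proof.\qed

\appendix
\section{Auxiliary results}\label{app}

\subsection{The function $\psi$}

The function $\psi$ is jointly convex, even in $u$, increasing in $|u|$ and decreasing in $w$. It satisfies $\psi(u,w)\le u^2/w$, and for $\lambda>0$,
\begin{equation}\label{eq:psi1}
\psi(\lambda u,\lambda w)=\lambda\psi(u,w),\qquad\psi(\lambda u,w)\le\max\{\lambda,\lambda^2\}\psi(u,w).
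\end{equation}
For $p\le q$, the inequality $1+|u|/p\le(1+|u|/q)\,q/p$ gives
\begin{equation}\label{eq:psi2}
\psi(u,p)\le\psi(u,q)+|u|\log(q/p).
\end{equation}
Independent symmetric real variables $\xi_j$ satisfy
\begin{equation}\label{eq:psi3}
\E\psi\Big(\sum_j\xi_j,w\Big)\le2\,\E\psi\Big(\Big(\sum_j\xi_j^2\Big)^{1/2},w\Big)\le2\sum_j\E\psi(\xi_j,w).
\end{equation}
For the first inequality, condition on the $|\xi_j|$ and use $\psi(\lambda u,w)\le(1+\lambda^2)\psi(u,w)$. The second holds because $\psi(u,w)/u^2$ decreases in $|u|$.

\subsection{Classical inequalities}

Let $X$ have independent coordinates, let $X'$ be an independent copy, and let $A$ be symmetric with zero diagonal. The decoupling theorem of de la Pe\~na and Montgomery-Smith \cite{dlPMS} states that for all $t>0$,
\begin{equation}\label{eq:dec}
\Prob(|X^TAX|>t)\le C\,\Prob(C|X^TAX'|>t),
\end{equation}
and that the same holds with the two forms interchanged.

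Let $\xi_i$ be independent symmetric vectors in a Banach space with norm $|\cdot|$, and put $\Sigma:=\sum_i\xi_i$. L\'evy's inequalities \cite[Proposition 2.3]{LT} give, for every set $J$ of indices,
\begin{equation}\label{eq:levy}
\Prob\Big(\Big|\sum_{i\in J}\xi_i\Big|>t\Big)\le2\,\Prob(|\Sigma|>t),\qquad\Prob\big(\max_i|\xi_i|>t\big)\le2\,\Prob(|\Sigma|>t).
\end{equation}
The Hoffmann-J{\o}rgensen inequality \cite[Proposition 6.8]{LT} gives, for $s\ge1$,
\begin{equation}\label{eq:HJ}
\|\Sigma\|_s\le6\big(t_0+\|\max_i|\xi_i|\|_s\big),\qquad t_0:=\inf\{t>0:\Prob(|\Sigma|>t)\le(8\cdot3^s)^{-1}\}.
\end{equation}
Applying this with $2s$, and bounding $t_0$ by $72\|\Sigma\|_s$ through Markov's inequality, we obtain
\begin{equation}\label{eq:HJ2}
\|\Sigma\|_{2s}\le C\big(\|\Sigma\|_s+\|\max_i|\xi_i|\|_{2s}\big),\qquad s\ge1.
\end{equation}

The last lemma is a standard comparison principle; see \cite[Chapter 3]{KW}.

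\begin{lemma}\label{lem:compare}
Let $\xi$ and $\zeta$ be vectors with independent symmetric coordinates. Let $\kappa\ge1$ be an integer and $\lambda>0$. Suppose that $\Prob(|\xi_i|>t)\le\kappa\,\Prob(\lambda|\zeta_i|>t)$ for all $i$ and all $t>0$. Then for all $b$ and all $t>0$,
\begin{align*}
\Prob(|\langle b,\xi\rangle|>t)&\le2\kappa\,\Prob(\kappa\lambda|\langle b,\zeta\rangle|>t),\\
\Prob(|\xi^TA\xi|>t)&\le C\kappa^2\,\Prob(C\kappa^2\lambda^2|\zeta^TA\zeta|>t).
\end{align*}
\end{lemma}

\begin{proof}
Let the $\theta_i$ be independent and uniform on $\{1,\dots,\kappa\}$, and write $\xi_i=\sum_{m=1}^\kappa\xi_i\one(\theta_i=m)$. For each $m$, the variable $|\xi_i|\one(\theta_i=m)$ is stochastically dominated by $\lambda|\zeta_i|$. Couple these absolute values monotonically, use common independent signs, and condition on the absolute values. The contraction principle \cite[Theorem 4.4]{LT} states that, for random signs $\varepsilon_i$ and $|c_i|\le|d_i|$,
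\[
\Prob\Big(\Big|\sum_ic_i\varepsilon_i\Big|>t\Big)\le2\,\Prob\Big(\Big|\sum_id_i\varepsilon_i\Big|>t\Big).
\]
A union bound over $m$ gives the first claim. For the second, decouple by \eqref{eq:dec} and apply the first claim conditionally to each of the two copies.
\end{proof}

\end{document}
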